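\documentclass[12pt,oneside]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\Ent}{\mathsf H}
\newcommand{\Inf}{\mathsf I}
\newcommand{\KL}{\mathsf D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\s}{\sigma}
\newcommand{\bs}{\bar\sigma}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newtheorem{theorem}{THEOREM}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newenvironment{proof}{\par\noindent{\it Proof.} }{\hfill$\Box$\par\medskip}

\begin{document}

\begin{center}{\sc\Large Two-Step Replica Symmetry Breaking\\ for a Nearest-Neighbour\\[1mm] Gaussian Random Energy Model}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
Place an independent two-level Derrida--Gardner energy on every edge of a torus of dimension $d\ge3$. The result is a spin glass with finitely many states per site, nearest-neighbour interactions and i.i.d.\ Gaussian couplings. We prove that, in an open range of positive temperatures and for a large but fixed number of states, replica symmetry is broken at two nested levels, uniformly in the volume. The agreement between two replicas has long-range order at each level, the overlap distribution has three separated peaks and is not self-averaging, and the overlaps of any given number of replicas are close in law to those of Ruelle's two-level cascade. No perturbation is added to the Hamiltonian, and no average over the temperature is taken.
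\end{abstract}

\section{Introduction, Definitions and Results}

Contucci, Degli Esposti, Giardin\`a and Graffi \cite{CDGG} established the thermodynamic limit for a class of correlated Gaussian random energy models that includes the GREM \cite{DG}. They asked whether such models have the hierarchical structure postulated by Ruelle \cite{Ru}. In mean field both matters are now well understood. The limit exists even without convexity \cite{Ho,CHI}, and Ruelle's cascades describe the GREM \cite{BoK} and the generic $p$-spin models \cite{Pa}.

Whether the hierarchy survives in finite dimension is an old question; see \cite{Ch} for a recent account. Short-range models satisfy the Ghirlanda--Guerra identities for the edge overlap \cite{GG,CG}, but these also hold when the overlap is trivial. For the Edwards--Anderson model the evidence for ultrametricity is numerical \cite{CGGPV}, and spin-glass order itself is unproved \cite{Pei}. Chatterjee \cite{Ch} found several mean-field features in the random field Ising model, with two pure states and a field that vanishes with the volume. Franz and Toninelli \cite{FT} obtained mean-field behaviour for Kac models on the scale of the interaction range. Bolthausen and Kistler \cite{BK} studied ultrametricity for coupled random energy models with a fixed number of blocks. The one-level, one-dimensional version of our model appears in \cite{FPR}. We know of no finite-range model with fixed i.i.d.\ couplings for which a hierarchy of more than one level has been proved. Here we give such a model in every dimension $d\ge3$.

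The rest of this section contains the definitions and the theorem. Section 2 contains the proof. Section 3 spells out the result at a fixed number of states and in terms of Ising spins.

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$, where $L\ge4$ is a power of $2$. Let $N=L^d$ and let $\cE$ be the set of the $dN$ nearest-neighbour edges. Given integers $Q\ge2$ and $K\geq1$, a spin $\s_x$ takes values in $\Sigma=[Q]\times[Q^K]$. Its first component is the {\it coarse spin} $\bs_x\in[Q]$. For $e=xy$ we write $\s_e=(\s_x,\s_y)$ and $\bs_e=(\bs_x,\bs_y)$.

\begin{definition}
Let $J_{1,e}(a,a')$, $a,a'\in[Q]$, and $J_{2,e}(a,a')$, $a,a'\in\Sigma$, with $e\in\cE$, be independent standard Gaussian variables. For $b_1,b_2>0$ and $B\subset\cE$ put
\begin{equation}
E_B(\s)=\sum_{e\in B}\big[b_1J_{1,e}(\bs_e)+b_2J_{2,e}(\s_e)\big].
\end{equation}
The partition function and the Gibbs measure are
\begin{equation}
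Z=|\Sigma|^{-N}\sum_\s e^{E_\cE(\s)},\qquad \mu(\s)=|\Sigma|^{-N}e^{E_\cE(\s)}/Z .
\end{equation}
We denote by $\P$ and $\E$ the joint law and expectation of $J$ and of independent samples (replicas) from $\mu$.
\end{definition}

The inverse temperature is absorbed in $b_1,b_2$. We parametrize these by two numbers $m_1,m_2$:
\begin{equation}
M=M_1=\log Q,\quad M_2=KM,\quad \theta_j=\sqrt{2M_j/d},\quad b_j=\theta_j/m_j .
\end{equation}

\begin{definition}
For two configurations $\s,\s'$ put $q_1(x)={\bf 1}\{\bs_x=\bs'_x\}$ and $q_2(x)={\bf 1}\{\s_x=\s'_x\}$. For $e=xy$ put $q_j(e)=q_j(x)q_j(y)$. The overlaps are
\begin{equation}
R_j(\s,\s')=\frac1{dN}\sum_{e\in\cE}q_j(e),\qquad j=1,2 .
\end{equation}
\end{definition}

The covariance of $E_\cE$ is thus $dN(b_1^2R_1+b_2^2R_2)$.

\begin{definition}
Let $0<m_1<m_2<1$. Let $(u_i)$ be a Poisson process on $(0,\infty)$ with intensity $u^{-1-m_1}du$. For each $i$ let $(u_{ii'})_{i'}$ be an independent one with intensity $u^{-1-m_2}du$. Ruelle's cascade is the random probability measure on pairs $(i,i')$ with weights proportional to $u_iu_{ii'}$. Two samples from it have $R_1=1$ if their first indices agree and $R_2=1$ if both indices agree. Otherwise these overlaps are $0$.
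\end{definition}

\begin{theorem}\label{main}
Let $d\ge3$ and $0<m_2<1$. For every sufficiently large integer $K$ there is $m_*\in(0,m_2)$ such that the following holds for all $0<m_1\le m_*$.
\begin{enumerate}
\item {\rm (Long-range order at both levels.)} For $j=1,2$,
\begin{equation}\label{lro}
\lim_{Q\to\infty}\ \sup_L\ \max_{x,y\in\Lambda}\ \P\big(q_j(x)\ne q_j(y)\big)=0 .
\end{equation}
\item {\rm (Ruelle's cascade.)} For every $k$ and every continuous function $\Phi$ of the overlaps $R_1,R_2$ among $k$ replicas,
\begin{equation}\label{rpc}
\lim_{Q\to\infty}\ \sup_L\ \big|\E\,\Phi-\E^{\rm Ruelle}_{m_1,m_2}\Phi\big|=0 .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
{\rm The point is that the supremum over $L$ is taken before $Q\to\infty$. One fixed nearest-neighbour model is therefore close to the cascade in all volumes, including $L\to\infty$. There is no conflict with the theorem of Newman and Stein \cite{NS}, which concerns the overlap in a single translation-covariant infinite-volume state.}
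\end{remark}

\begin{remark}
{\rm At fixed $Q$ the description is approximate, and we do not exclude finer structure inside the three peaks. We treat two levels only, with $m_1$ small compared with $m_2$. Nothing is claimed about the Edwards--Anderson model.}
\end{remark}

\section{Proof}

We use a Peierls argument for the set on which two replicas agree. A contour costs a surface term, which competes with bulk fluctuations. Two different fluctuating quantities can be controlled on all contours at once: an entropy, which is dominated by the second level when $K$ is large, and a free energy, which is dominated by the first level when $m_1$ is small. The first gives (\ref{lro}) for $j=2$ (Lemmas \ref{conc}--\ref{fine}). That result is then used to produce the surface tension for $j=1$ (Lemmas \ref{area}--\ref{coarse}).

The coarse-graining of contours is that of Fisher, Fr\"ohlich and Spencer \cite{FFS}, as used by Ding and Zhuang \cite{DZ}. The functional $G_B$ below is due to Aizenman and Wehr \cite{AW}. Lemma \ref{conc} builds on Maurey's use of the Pr\'ekopa--Leindler inequality \cite{Ma}.

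\medskip\noindent{\bf Notation.} Throughout, $d,K$ and $0<m_1<m_2<1$ are fixed. The symbols $o(\cdot)$ and $O(\cdot)$ refer to $Q\to\infty$, uniformly in $L$ and in all vertices and sets involved. Put $\bar M=M_1+M_2=\log|\Sigma|$ and $b=(b_1^2+b_2^2)^{1/2}=O(\sqrt M)$. We write $\gamma$ for the standard Gaussian measure, $\Av$ for an average over specified Gaussian variables, and $\Ent,\Inf,\KL$ for entropy, mutual information and relative entropy.

For $U\subset\Lambda$, let $\cE(U)$ be the set of edges inside $U$ and $\partial U$ the set of edges leaving it. Let $\Gamma_U$ be the set of vertices of $U$ that meet $\partial U$, and put $U^\circ=U\setminus\Gamma_U$ and $J_U=J_{\cE(U)}$. With $n=|\partial U|$ we have $|\cE(U)|=d|U|-n/2$ and $n/2d\le|\Gamma_U|\le n$.

A {\it gauge transformation} applies at each site a permutation of $\Sigma$ that preserves the partition by coarse spins, and relabels $J$ accordingly. These transformations preserve $\P$ and act transitively on configurations. Hence $\s$ is uniform, and given $\s$ the couplings have density $\rho=e^{E_\cE(\s)}/Z$ with respect to $\gamma$. This density is log-concave in $J$. Let $\rho_B$ be its marginal on $J_B$, and define
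\begin{equation}
X_B=E_B(\s)-\log\rho_B,\qquad G_B=\E[\log Z\,|\,J_B],\qquad f=\frac{\E\log Z}{dN}.
\end{equation}
Note that $X_\emptyset=0$ and $X_\cE=G_\cE=\log Z$. By gauge invariance $\P(\s_U|J_U)=|\Sigma|^{-|U|}\rho_{\cE(U)}$. The Markov property of $\mu$ then gives
\begin{equation}\label{link}
\log\P(\s_{\Gamma_U}|J_U)=\log\rho_{\cE(U)}-\bar M|U|-\log\mu(\s_{U^\circ}|\s_{\Lambda\setminus U^\circ}).
\end{equation}

\noindent{\bf Standard facts.}
\begin{enumerate}
\item[(F1)] A $\kappa$-Lipschitz function of standard Gaussians exceeds its mean by $t$ with probability at most $e^{-t^2/2\kappa^2}$. The mean of the maximum of $k$ such functions exceeds the largest mean by at most $\kappa\sqrt{2\log k}$.
\item[(F2)] To {\it split} a coupling is to replace $J_{j,e}(a,a')$ by $\sqrt\lambda\,g(a)+\sqrt{1-\lambda}\,h(a')$, with $0\le\lambda\le1$ and new independent standard Gaussians $g,h$. This preserves variances and increases covariances. By the comparison of \cite{Ka,CDGG} it cannot increase $\Av\log Z$, whatever the values of the other couplings.
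\item[(F3)] For independent standard Gaussians, $\Av\max_{i\le k}g_i$ equals $\sqrt{2\log k}+O(1)$ and is at least $c\sqrt{\log k}$. For $\log k=O(M)$ and $0\le\beta=O(\sqrt M)$, the REM formula \cite{De} reads
\[
\Av\log\sum_{i\le k}e^{\beta g_i}=\varphi(\beta,\log k)+o(M),\quad \varphi(\beta,s)=\max_{0\le t\le\sqrt{2s}}\big(s-\tfrac{t^2}2+\beta t\big).
\]
\item[(F4)] (Shearer \cite{Sh}.) A translation-invariant finite-valued field $X$ satisfies $\Ent(X_U)\ge\frac{|U|}N\Ent(X)$, also conditionally on $J$. Dually, for any law $\nu$ of $J$, the average of $\KL(\nu_{B'}\|\gamma)$ over the images $B'$ of $B$ under the automorphisms of the torus is at most $\frac{|B|}{dN}\KL(\nu\|\gamma)$.
\item[(F5)] A random variable $i\in[k]$ has $\Ent(i)\le\E\log i+\log(1+\log k)$.
\item[(F6)] Given $\s$ and the remaining couplings, consider any family of couplings that do not occur in $E_\cE(\s)$. Their density with respect to $\gamma$ is proportional to $1/Z$, which is decreasing. By Harris' inequality, an increasing event in these couplings is at most as likely as under $\gamma$.
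\end{enumerate}

We call $\phi$ {\it $\kappa$-sub-Gaussian} if $\E e^{t(\phi-\E\phi)}\le e^{t^2\kappa^2}$ for all real $t$.

\begin{lemma}\label{conc} {\bf Concentration.}
A gauge-invariant function of $(J,\s)$ that is $\kappa$-Lipschitz in $J$ is $\kappa$-sub-Gaussian. For all $B,B'\subset\cE$, each of
\[
E_B(\s)-E_{B'}(\s),\qquad G_B-G_{B'},\qquad \log\rho_B-\log\rho_{B'}
\]
is $Cb\sqrt{|B\triangle B'|}$-sub-Gaussian, with $C$ absolute.
\end{lemma}

\begin{proof}
Condition on $\s$; this does not change the law of a gauge-invariant function. Passing through $B\cap B'$, we may assume $B\subset B'$. Write $\bx=J_B$ and $\by=J_{B'\setminus B}$. Let $p(\bx,\by)$ be their Lebesgue density, $p(\bx)$ its marginal, and $\pi_\bx$ the conditional law of $\by$. By Pr\'ekopa's theorem $\rho_{B'}$ is log-concave, so
\[
p\big(\tfrac{\bx+\bx'}2,\tfrac{\by+\by'}2\big)\ge\sqrt{p(\bx,\by)p(\bx',\by')}\;e^{|\by-\by'|^2/8}.
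\]
If $\phi$ is $\kappa$-Lipschitz, then $|\by-\by'|^2/8\ge\frac t2(\phi(\by)-\phi(\by'))-t^2\kappa^2/2$. The Pr\'ekopa--Leindler inequality in $\by$ gives
\begin{equation}\label{pl}
p\big(\tfrac{\bx+\bx'}2\big)\ge\sqrt{p(\bx)\pi_\bx(e^{t\phi})\,p(\bx')\pi_{\bx'}(e^{-t\phi})}\;e^{-t^2\kappa^2/2}.
\end{equation}
Taking $\bx=\bx'$ and using Jensen's inequality, we see that $\phi$ is $\kappa$-sub-Gaussian under $\pi_\bx$. The case $B=\emptyset$, $B'=\cE$ is the first claim, which covers $E_{B'}-E_B$. The claim for $G$ follows from Gaussian concentration in $\by$, since $J$ has law $\gamma$ and $\E[G_{B'}|J_B]=G_B$.

Now let $\xi(\bx,\by)=\log\rho_{B'}-\log\rho_B$. The gradient of $\log\rho$ in the couplings of one edge has norm at most $\sqrt2\,b$, and taking marginals preserves this bound. So $\xi$ is $\kappa$-Lipschitz in $\by$ with $\kappa=b\sqrt{2|B'\setminus B|}$. Given $\bx$, it is $\kappa$-sub-Gaussian around $D(\bx)=\KL(\pi_\bx\|\gamma)$.

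It remains to control $D$. Since $e^{\xi(\bx,\cdot)}$ is a probability density with respect to $\gamma$, Gibbs' inequality gives $\pi_{\bx'}(\xi(\bx,\cdot))\le D(\bx')$. Apply (\ref{pl}) with $\phi=\xi(\bx,\cdot)$ and $t\ge0$, and use Jensen's inequality:
\[
p\big(\tfrac{\bx+\bx'}2\big)\ge\sqrt{p(\bx)e^{tD(\bx)}\,p(\bx')e^{-tD(\bx')}}\;e^{-t^2\kappa^2/2}.
\]
Pr\'ekopa--Leindler in $\bx$ yields $\E e^{tD}\,\E e^{-tD}\le e^{t^2\kappa^2}$. Hence $D$ is $\kappa$-sub-Gaussian and $\xi$ is $\sqrt2\kappa$-sub-Gaussian.
\end{proof}

To treat both levels together, let $\s^{(1)}=\bs$ and $\s^{(2)}=\s$.

\begin{lemma}\label{edge} {\bf One edge.}
Let $e_j=\E J_{j,e}(\s_e^{(j)})$. Then $e_j=\theta_j+o(\sqrt M)$ and $\P(q_j(e)=0)=m_j+o(1)$. Moreover
\begin{equation}\label{oneedge}
\Ent(\s^{(j)}_e\,|\,J\setminus J_{j,e})\le M_j/d+o(M),\qquad \Ent(\s_e|J)=o(M).
\end{equation}
\end{lemma}

\begin{proof}
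Apply $(\sum z_i)^m\le\sum z_i^m$ and Jensen's inequality, with exponent $m_2$ for the sum over second components and $m_1$ for the sum over coarse spins. This gives
\[
\frac{\E\log Z}N+\bar M\le\sum_j\Big(\frac{M_j}{m_j}+\frac{d\,m_jb_j^2}2\Big)=d(b_1\theta_1+b_2\theta_2).
\]
For a lower bound, split all couplings with $\lambda=1/2$. The sites become independent, with a field of variance $d$ at each level. Choosing the best coarse spin and then the best second component gives the same value up to $o(M)$. This holds on an open set of $(m_1,m_2)$, and $\E\log Z$ is convex in $(b_1,b_2)$ with gradient $dN(e_1,e_2)$. Hence $e_j=\theta_j+o(\sqrt M)$. Gaussian integration by parts gives $e_j=b_j\P(q_j(e)=0)$.

Condition on all couplings except $J_{j,e}$, whose entries we call $g_i$. Then $\s_e^{(j)}$ takes the value $i$ with probability proportional to $w_ie^{b_jg_i}$, where we order the values so that $w_1\ge w_2\ge\cdots$. Take $t=\theta_j+\epsilon\sqrt M$ and $t'=t+\epsilon\sqrt M<b_j$. By Lemma \ref{conc}, the selected $i$ has $g_i\le t$ with probability $1-o(1)$.

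Let $k\ge e^{t'^2/2}$. The indices $i\in[k,2k)$ with $g_i\le t$ have mean total weight at most $w_kk\,e^{b_jt-t^2/2}$. By (F3) and (F1), the indices $i\le k$ have total weight at least $w_kk\,e^{b_jt'-t'^2/2-o(M)}$, except with probability $o(1/M)$. The ratio of these bounds is at most $e^{-cM}$. Summing over the $O(M)$ dyadic values of $k$, we get $\log i\le t'^2/2+1$ with probability $1-o(1)$. Now (F5) gives the first bound in (\ref{oneedge}).

A law with mean $v$ has relative entropy at least $|v|^2/2$ with respect to $\gamma$. Thus $\Inf(\s_e;J_{2,e}\,|\,J\setminus J_{2,e})\ge e_2^2/2=M_2/d-o(M)$, which gives the second bound.
\end{proof}

Put $s=\Ent(\s|J)/N$, so that $s=o(M)$. By (F4),
\begin{equation}\label{means}
\E\log\rho_B=\Inf(\s;J_B)\le\frac{|B|}d(\bar M-s),\qquad\text{and so}\qquad \E X_B\ge f|B| .
\end{equation}

\begin{lemma}\label{surplus} {\bf Mean entropy on a boundary.}
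Let $\Omega$ be an event for two replicas $\s,\s'$, of probability $p>0$ and invariant under the automorphisms of the torus. Let $\Ent'$ denote entropy under $\P(\cdot|\Omega)$. Let $X$ be $\s$ or $(\s,\s')$, and put $h=\Ent'(X)/N$. Then for every $U\subset\Lambda$
\[
\Ent'(X_{\Gamma_U}|J_U)\ge\frac h{2d}|\partial U|-\frac2p .
\]
\end{lemma}

\begin{proof}
Put $s'=\Ent'(X|J)/N$ and $n=|\partial U|$. The law of $J$ given $\Omega$ has relative entropy at most $\log(1/p)$ with respect to $\gamma$. By (F4), $\Ent'(X_U)\ge h|U|$ and $\Inf'(X;J_U)\le(|U|-\frac n{2d})(h-s')+\log\frac1p$. Therefore
\[
\Ent'(X_U|J_U)\ge s'|U|+(h-s')\frac n{2d}-\log\frac1p .
\]
Under $\P$, the variables $X_{U^\circ}$ and $(X_{\Lambda\setminus U},J)$ are independent given $(X_{\Gamma_U},J_U)$. Conditioning also on ${\bf 1}_\Omega$ creates at most $\log2$ of mutual information. Hence, by (F4) applied to $\Lambda\setminus U^\circ$,
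\[
\Ent'(X_{U^\circ}|X_{\Gamma_U},J_U)\le\Ent'(X_{U^\circ}|X_{\Lambda\setminus U^\circ},J)+\frac{\log2}p\le s'|U^\circ|+\frac{\log2}p .
\]
Subtract, and use $|\Gamma_U|\ge n/2d$.
\end{proof}

\noindent{\bf Contours.} Fix distinct $x,y\in\Lambda$. Let $\cA$ be the family of sets $U$ that contain exactly one of $x,y$ and for which $U$ and $\Lambda\setminus U$ are both connected. Choose an origin $z\in\Lambda$; it determines nested partitions of $\Lambda$ into dyadic cubes. For a function $\epsilon$ on $\Lambda$ we write $\epsilon(V)=\sum_{v\in V}\epsilon(v)$.

\begin{lemma}\label{chain} {\bf Chaining.}
The constants $C$ in this lemma depend only on $d$. At most $e^{Cn}$ sets $U\in\cA$ have $|\partial U|=n$. There are sets $N_i(U)$, $i\ge0$, independent of $z$ and with $|N_i(U)|\le C2^i|\partial U|$, for which the following holds.

Let $Y$ be a random set function with $Y(\emptyset)=Y(\Lambda)=0$, and let $\epsilon_i\ge0$ be deterministic functions on $\Lambda$. Suppose that for all $i\ge0$, all unions $V,V'$ of dyadic cubes of side $2^i$ and all $t>0$,
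\begin{equation}\label{incr}
\P\Big(Y(V)-Y(V')>\epsilon_i(V\triangle V')+2t+\kappa2^{i/8}\sqrt{t|V\triangle V'|}\Big)\le5e^{-t}.
\end{equation}
Then
\[
\E\max_{U\in\cA}\frac{\big(Y(U)-\sum_i\epsilon_i(N_i(U))\big)_+}{|\partial U|}\le C(1+\kappa).
\]
\end{lemma}

\begin{proof}
Let $n=|\partial U|$. Let $U_i$ be the union of the dyadic cubes of side $2^i$ that are more than half filled by $U$. Thus $U_0=U$, and the last $U_i$ is $\emptyset$ or $\Lambda$. Call a dyadic cube of side $2^{i+1}$ {\it mixed} if it meets $U_i\triangle U_{i+1}$. Both $U$ and its complement fill a fraction at least $2^{-d-1}$ of a mixed cube. By the isoperimetric inequality in a cube, it contains at least $c2^{i(d-1)}$ edges of $\partial U$.

Let $N_i(U)$ be the set of vertices having that many edges of $\partial U$ within sup-distance $2^{i+1}$. Then $U_i\triangle U_{i+1}\subset N_i(U)$ and $|N_i(U)|\le C2^in$. Since $d\ge3$, there are at most $k_i=\lfloor Cn4^{-i}\rfloor$ mixed cubes of side $2^{i+1}$. Only the scales with $4^i\le Cn$ matter. In particular $\min(|U|,|\Lambda\setminus U|)\le Cn^{3/2}$, so $x$ or $y$ lies within distance $Cn$ of $\partial U$.

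We claim that a walk of length $Cn$ from $x$ or $y$ visits all endpoints of $\partial U$ (compare \cite{Ti}). Join two edges of $\partial U$ if they lie on a common plaquette. Every connected component is a cocycle modulo $2$. A union of components with trivial cohomology class is an edge boundary contained in $\partial U$. It is therefore empty or equal to $\partial U$, because $U$ and its complement are connected. The cohomology group is $\mathbb Z_2^d$, so there are at most $d+1$ components. If there are several, each is nontrivial and meets $L^{d-1}$ disjoint cycles. In that case $n\ge L$, and the components can be joined at cost $Cn$. This proves the claim.

The mixed cubes of side $2^{i+1}$ are specified by at most $k_i$ points along the walk, whose successive displacements have total length at most $Cn$. So $U_i\triangle U_{i+1}$ takes at most
\[
C^{k_i}\binom{Cn+dk_i}{dk_i}\le\exp\big(C(i+1)n4^{-i}\big)
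\]
values. Multiplying over the scales from $i$ upwards, the pair $(U_i,U_{i+1})$ takes at most $\exp(Cn2^{-3i/2})$ values. For $i=0$ this is the first assertion.

Apply (\ref{incr}) to all these pairs with $t=un2^{-3i/2}$, which is at least $cun^{1/4}$. For $u\ge u_0(d)$ the total probability of failure, summed over $n$ and $i$, is at most $Ce^{-cu}$. If there is no failure, then
\[
Y(U)-\sum_i\epsilon_i(N_i(U))\le\sum_i\big(2un2^{-3i/2}+C\kappa\sqrt u\,n2^{-i/8}\big)\le C(u+\kappa\sqrt u)\,n .
\]
Integrating over $u$ finishes the proof.
\end{proof}

We say that a statement about $U\in\cA$ is {\it typical} if it fails with probability at most $Ce^{-cM|\partial U|}$, with $c,C$ independent of $Q,L,U$. By the count in Lemma \ref{chain}, a typical statement holds for all $U\in\cA$ at once with probability $1-o(1)$.

\begin{lemma}\label{spread} {\bf Entropy on every contour.}
With probability $1-o(1)$,
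\[
\P(\s_{\Gamma_U}|J_U)\le e^{-\bar M|\partial U|/3d}\qquad\text{for all }U\in\cA .
\]
\end{lemma}

\begin{proof}
Given the origin $z$, order $\Lambda$ so that every dyadic cube is an interval. Put $\eta_v=-\log\mu(\s_v|\s_{<v})\geq0$ and
\[
T^z(U)=\log\rho_{\cE(U)}-\bar M|U|+\eta(U).
\]
Then $T^z(\emptyset)=T^z(\Lambda)=0$. We verify (\ref{incr}) for $Y=T^z-\E T^z$ by bounding $\eta$ between two local fields.

Let $r_0$ be a power of $2$, to be chosen later. At scale $\ell=2^i$ put $r=\min(L,r_0\ell\,2^{\lfloor i/8d\rfloor})$. Let $W(v)$ be the dyadic cube of side $r$ containing $v$, and let $\Gamma$ be the union of the sets $\Gamma_W$ over all such cubes. Define
\[
\eta_v^+=-\log\P\big(\s_v\,\big|\,(\s_{v'})_{v'<v,\,v'\in W(v)},\,J_{W(v)}\big),\qquad \eta_v^-=-\log\mu(\s_v|\s_{<v},\s_\Gamma).
\]
Both depend only on the spins and couplings in $W(v)$, and $\E\eta^-_v\le\E\eta_v\le\E\eta^+_v$. Let $\epsilon_i(v)=\E(\eta_v^+-\eta_v^-)$. The chain rule gives
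\begin{equation}\label{gap}
\epsilon_i(W)=\Ent(\s_{\Gamma_W}|J_W)\le2d\bar Mr^{d-1},
\end{equation}
and $\epsilon_i=0$ if $r=L$. For every $V\subset\Lambda$,
\[
\E e^{\eta(V)-\eta^+(V)}\le1,\qquad \E e^{\eta^-(V)-\eta(V)}\le1 .
\]
Indeed, reveal the spins in order, starting from the knowledge of $J$ in the first case and of $(J,\s_\Gamma)$ in the second. Each factor is a probability vector divided by the true conditional law, so it has conditional mean at most one.

Now let $V$ be a union of dyadic cubes of side $\ell$. On each of them the sum of $\eta^\pm$ telescopes to a difference of two log-probabilities. Its gradient in the couplings of an edge of $W$ has norm at most $3b$. Each $W$ contains at most $(r/\ell)^d$ of these cubes, so $\eta^\pm(V)$ is $Cb(r/\ell)^d\sqrt{|V|}$-Lipschitz. By Lemma \ref{conc} and Markov's inequality, each of the two bounds
\[
\pm\big(\eta(V)-\E\eta(V)\big)\le\epsilon_i(V)+t+Cb\,r_0^d\,2^{i/8}\sqrt{t|V|}
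\]
fails with probability at most $2e^{-t}$. Combining them with Lemma \ref{conc} for $\log\rho$ gives (\ref{incr}) with $\kappa=Cb\,r_0^d=o(M)$.

Next we average over $z\in\Lambda$, and denote the averages by $\bar T$ and $\bar\eta$. By (\ref{gap}) the average of $\epsilon_i(v)$ is at most $2d\bar M/r$, and it vanishes if $r=L$. So the average of $\sum_i\epsilon_i(N_i(U))$ is at most $C(d)\bar Mn/r_0$, where $n=|\partial U|$. Also $\E\bar\eta_v=s$, so (\ref{means}) gives $\E\bar T(U)\le-(\bar M-s)n/2d$. By Lemma \ref{chain} and Markov's inequality, with probability $1-o(1)$,
\[
\bar T(U)\le\Big(-\frac1{2d}+\frac{C(d)}{r_0}+o(1)\Big)\bar Mn\qquad\text{for all }U\in\cA .
\]

Finally, $e^{-\eta(U^\circ)}$ sums to one over $\s_{U^\circ}$ when the other spins are fixed. Hence $\E[e^{-\eta(U^\circ)}/\mu(\s_{U^\circ}|\s_{\Lambda\setminus U^\circ})]=1$. By Jensen's inequality the same expectation with $\bar\eta$ is at most one. So the bound
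\[
-\log\mu(\s_{U^\circ}|\s_{\Lambda\setminus U^\circ})\le\bar\eta(U)+\bar Mn/r_0
\]
is typical. Insert it in (\ref{link}) and take $r_0=r_0(d)$ large.
\end{proof}

For $A\subset\Lambda$ write $A'=\Lambda\setminus A$ and $n=|\partial A|$. Let $\mathcal C_j(A)$ be the event that $q_j=0$ on $\Gamma_A$ and $q_j=1$ on $\Gamma_{A'}$. If $q_j(x)\ne q_j(y)$, then $\mathcal C_j(A)$ occurs for some $A\in\cA$. Indeed, if $q_j(x)=0$, delete the component of $x$ in $\{q_j=0\}$ and let $A'$ be the component of $y$ in what remains. Thus (\ref{lro}) follows once we show that, with probability $1-o(1)$ over $(J,\s)$,
\begin{equation}\label{peierls}
\mu\{\s':\mathcal C_j(A)\}\le e^{-Mn}\qquad\text{for all }A\in\cA .
\end{equation}

For a configuration $\omega$ on $\Gamma_{A'}$, define the partition functions of the two sides,
\[
u(\omega)=|\Sigma|^{-|A'|}\!\!\sum_{\tau\in\Sigma^{A'}:\ \tau_{\Gamma_{A'}}=\omega}\!\!e^{E_{\cE(A')}(\tau)},\qquad
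v(\omega)=|\Sigma|^{-|A|}\sum_{\tau\in\Sigma^A}e^{E_{\cE(A)\cup\partial A}(\tau,\omega)} .
\]
Then $Z=\sum_\omega u(\omega)v(\omega)$. Let $\bar u(\bar\omega)$ be the sum of $u$ over the configurations with coarse part $\bar\omega$.

\begin{lemma}\label{fine} {\bf Order at the second level.}
If $K\ge K_0(d,m_2)$, then (\ref{lro}) holds for $j=2$.
\end{lemma}

\begin{proof}
Write $v(\omega)=\sum_\zeta v(\omega,\zeta)$, where $\zeta$ is the coarse part of $\tau$ on $\Gamma_A$. Let $v^{\ne}(\zeta)$ be the part of $v(\s_{\Gamma_{A'}},\zeta)$ in which $\tau$ differs from $\s$ at every vertex of $\Gamma_A$. Let $\Av$ be the average over $J_{2,e}$, $e\in\partial A$. The quantity $\psi(\bar\omega,\zeta)=\Av\log v(\omega,\zeta)$ depends on $\omega$ only through $\bar\omega$.

Put $t=3b_2\sqrt M\,n$. We claim that each of the following bounds fails with probability at most $e^{-9Mn/2}$:
\begin{align*}
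\log v^{\ne}(\zeta)&\le\psi(\bs_{\Gamma_{A'}},\zeta)+t,\\
\log Z&\ge\log\bar u(\bar\omega)+\psi(\bar\omega,\zeta)-t .
\end{align*}
The first follows from (F6) and (F1), because the second-level couplings on $\partial A$ that occur in $v^{\ne}$ do not occur in $E_\cE(\s)$. For the second, Jensen's inequality gives $\Av\log Z\ge\log\bar u(\bar\omega)+\psi(\bar\omega,\zeta)$, and (F1) applies. There are at most $Q^{2n}$ pairs $(\bar\omega,\zeta)$, so typically all these bounds hold. In that case
\[
\mu\{\s':\mathcal C_2(A)\}=\frac{u(\s_{\Gamma_{A'}})}Z\sum_\zeta v^{\ne}(\zeta)\le Q^{2n}e^{2t}\,\pi(\s_{\Gamma_{A'}}),
\]
where $\pi(\omega)=Q^{-|\Gamma_{A'}|}u(\omega)/\bar u(\bar\omega)$.

Now $\pi$ is a probability vector determined by $J_{A'}$. By Markov's inequality, typically $\pi(\s_{\Gamma_{A'}})\le Q^n\,\P(\s_{\Gamma_{A'}}|J_{A'})$. Lemma \ref{spread} then gives
\[
\log\mu\{\s':\mathcal C_2(A)\}\le\Big(3+\frac{6\sqrt{2K/d}}{m_2}-\frac{K+1}{3d}\Big)Mn ,
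\]
which is (\ref{peierls}) for large $K$.
\end{proof}

For the first level we must show that part of the entropy on a boundary is carried by the coarse spins. Since $M_1$ is much smaller than $M_2$, this needs a sharp converse to Lemma \ref{surplus}.

\begin{lemma}\label{area} {\bf Upper bound on the boundary entropy.}
For every $A\subset\Lambda$,
\[
\Ent(\s_{\Gamma_A}|J_A)+\Ent(\s_{\Gamma_{A'}}|J_{A'})\le\big(\bar M/d+o(M)\big)n .
\]
\end{lemma}

\begin{proof}
{\it Step 1: the best splitting of a coupling loses only $o(M)$.} Let $\mathbb L$ be the set of multiples of $1/\lceil M\rceil$ in $[0,1]$. We claim that, uniformly over nonzero matrices $w\ge0$,
\begin{multline}\label{split}
\Av\log\sum_{a,a'}w(a,a')e^{b_jJ_{j,e}(a,a')}\\
\le\Av\log\sum_{\lambda\in\mathbb L}\sum_{a,a'}w(a,a')e^{b_j(\sqrt\lambda g(a)+\sqrt{1-\lambda}h(a'))}+o(M).
\end{multline}
Normalize so that $\max w=1$; the average on the right is then nonnegative. Put the entries below $e^{-CM}$ in one class. If $C$ is large, their sum on the left has negative mean logarithm. Group the other entries by $\lfloor\log w\rfloor$. Within each group, classify the rows by the dyadic range of their number of entries.

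There are $O(M^2)$ classes, so by (F1) it suffices to bound the left side for one class. Suppose it has $k_1$ rows, each with between $k_2$ and $2k_2$ entries, all within a factor $e$ of $w_0$. By (F3) its contribution is at most $\log w_0+\varphi(b_j,\log k_1k_2)+o(M)$. On the right, keep this class and one value of $\lambda$. Jensen's inequality in $h$ and (F3) give the lower bound
\[
\log w_0+\varphi(\sqrt\lambda\,b_j,\log k_1)+\varphi(\sqrt{1-\lambda}\,b_j,\log k_2)-o(M).
\]
Since $\varphi(\sqrt\lambda\beta,\lambda s)=\lambda\varphi(\beta,s)$, the two bounds agree up to $o(M)$ for the $\lambda\in\mathbb L$ nearest to $\log k_1/\log k_1k_2$. (If $k_1k_2=1$, any $\lambda$ works.) This proves (\ref{split}).

{\it Step 2: the two sides are nearly independent.} Fix $J_A,J_{A'}$, and let $\Av$ be the average over the remaining Gaussians. Write $\s_\partial=(\s_{\Gamma_A},\s_{\Gamma_{A'}})$, and let $\bar\mu$ be its law given $J_A,J_{A'}$. For $\lambda\in\mathbb L^{2n}$, split the $2n$ coupling matrices on $\partial A$ accordingly and call the partition function $Z^\lambda$. The averaged law of $\s_\partial$ in this system is a product $\pi^\lambda_A\otimes\pi^\lambda_{A'}$, whose factors depend only on $J_A$ and on $J_{A'}$ respectively.

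Restrict the sums to $\s_\partial\in S$, for a nonempty set $S$. Apply (\ref{split}) to one coupling matrix at a time, and then (F1):
\[
\Av\log Z(S)\le\max_\lambda\Av\log Z^\lambda(S)+o(M)n .
\]
By (F2), $\Av\log Z\ge\Av\log Z^\lambda$ for all $\lambda$. Let $\pi_A$ be the average of the $\pi_A^\lambda$ over $\lambda$, mixed in equal parts with the uniform law, and define $\pi_{A'}$ likewise. By Jensen's inequality and $\log|\mathbb L|=o(M)$,
\[
\Av\log\mu(S)\le\log(\pi_A\otimes\pi_{A'})(S)+o(M)n .
\]

Take $S=\{\bar\mu>e^{\epsilon Mn}\pi_A\otimes\pi_{A'}\}$. The right side is then at most $-\epsilon Mn/2$, so $\bar\mu(S)=o(1)$ by (F1). Off $S$ we have $-\log(\pi_A\otimes\pi_{A'})\le-\log\bar\mu+\epsilon Mn$, and on $S$ the left side of this inequality is $O(Mn)$. Since $\epsilon$ is arbitrary, Gibbs' inequality gives
\[
\Ent(\s_{\Gamma_A}|J_A)+\Ent(\s_{\Gamma_{A'}}|J_{A'})\le\Ent(\s_\partial|J_A,J_{A'})+o(M)n .
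\]

{\it Step 3.} By the chain rule and the independence of the couplings,
\[
\Ent(\s_\partial|J_A,J_{A'})\le\sum_{e\in\partial A}\Big[\Ent(\s_e|J)+\sum_j\Inf(\s;J_{j,e}\,|\,J\setminus J_{j,e})\Big].
\]
Given the other couplings, $J_{j,e}$ depends on $\s$ only through $\s_e^{(j)}$. So (\ref{oneedge}) bounds each bracket by $\bar M/d+o(M)$.
\end{proof}

From now on $K\ge K_0$, $\delta=1/(8d(K+1))$ and $m_1\le\delta m_2/4$.

\begin{lemma}\label{coarseent} {\bf Entropy of the coarse spins.}
For large $Q$ and every $A\subset\Lambda$,
\[
\Ent(\bs_{\Gamma_{A'}}|J_{A'})\ge\frac{m_2}{8d}\,Mn .
\]
\end{lemma}

\begin{proof}
We may assume $n\ge1$. We condition on two replicas that agree at the first level but not at the second:
\[
\Omega=\Big\{\frac1N\sum_vq_1(v)\ge1-\delta,\quad\frac1N\sum_vq_2(v)\le\delta\Big\}.
\]
By Lemmas \ref{edge} and \ref{fine} the second condition has probability $m_2+o(1)$. By Markov's inequality the first fails with probability at most $m_1/\delta+o(1)$. So $p=\P(\Omega)\ge m_2/2$. Primes on $\E,\Ent,\Inf$ refer to $\P(\cdot|\Omega)$.

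The event $\Omega$ is gauge invariant, so $\s$ is uniform given $\Omega$ and given its complement. Apply Lemma \ref{surplus} with $X=\s$ to both events and to both sets $A,A'$, and compare with Lemma \ref{area}. Since conditioning reduces entropy,
\begin{equation}\label{single}
\Ent'(\s_{\Gamma_A}|J_A)\le\Big(\frac{\bar M}{2d}+o(M)\Big)n .
\end{equation}

Given $\s,q_1,q_2$, the replica $\s'$ is uniform among the compatible configurations. It has at least $Q^K-1$ possible values wherever $q_2=0$. Lemma \ref{surplus} for the pair therefore gives
\[
\Ent'(\s_{\Gamma_A},\s'_{\Gamma_A}|J_A)\ge\Big(\frac{\bar M+(1-\delta)M_2}{2d}-o(M)\Big)n .
\]
On the other hand, reveal $\s$, then $\bs'$, then $\s'$ on $\Gamma_A$. By Fano's inequality the second step costs at most $(\delta M+\log2)n$. Using the symmetry between the two replicas,
\[
\Ent'(\s_{\Gamma_A},\s'_{\Gamma_A}|J_A)\le2\Ent'(\s_{\Gamma_A}|J_A)-\Ent'(\bs_{\Gamma_A}|J_A)+(\delta M+\log2)n .
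\]
Together with (\ref{single}), these give
\begin{equation}\label{upper1}
\Ent'(\bs_{\Gamma_A}|J_A)\le\Big(\frac M{2d}+\delta\bar M+o(M)\Big)n .
\end{equation}

By Lemma \ref{conc}, $\E'J_{1,e}(\bs_e)=e_1+O(1)$. As in Lemma \ref{edge}, this shift of the mean requires information:
\begin{align*}
\Ent'(\bs_{\Gamma_A}|J_A)+\Ent'(\bs_{\Gamma_{A'}}|J_{A'})&\ge\Inf'(\bs_{\Gamma_A\cup\Gamma_{A'}};J_{\partial A}\,|\,J_A,J_{A'})\\
&\ge\frac n2\big(e_1-O(1)\big)^2-\log\frac1p=\Big(\frac Md-o(M)\Big)n .
\end{align*}
Subtract (\ref{upper1}) and recall that $\delta\bar M=M/8d$. We obtain $\Ent'(\bs_{\Gamma_{A'}}|J_{A'})\ge Mn/4d$. The unconditional entropy is at least $p$ times this.
\end{proof}

Let $\hat v(\bar\omega)$ be $v(\omega)$ with the couplings $J_{2,e}$, $e\in\partial A$, set to zero. Let $\Psi_A$ be the average of $\log\hat v(\bar\omega)$ over $J_{1,e}$, $e\in\partial A$. It is a function of $J_A$ that does not depend on $\bar\omega$: the free energy of $A$ with a fixed coarse boundary condition.

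\begin{lemma}\label{glue} {\bf Surface tension.}
There is $c_1=c_1(d,m_2)>0$ such that, for large $Q$, every $A$ and every value of $J_A$,
\[
G_{\cE(A)}\ge\Psi_A+f|\cE(A')|+\big(c_1b_1\sqrt M-\bar M\big)n .
\]
\end{lemma}

\begin{proof}
Setting $J_{2,e}=0$ on $\partial A$ lowers the mean of $\log Z$, by convexity. Next split each $J_{1,e}$ on $\partial A$, giving variance $\lambda$ to the endpoint in $A'$. The partition function factorizes. The factor for $A$ has mean logarithm at least $\Psi_A-\lambda b_1\sqrt{2M}\,n$, because $1-\sqrt{1-\lambda}\le\lambda$.

To bound the factor for $A'$, we turn entropy into energy. Let $p_1\ge\dots\ge p_Q$ be a probability vector and $g$ a standard Gaussian vector in $\mathbb R^Q$. Choose $k$ with probability $k(p_k-p_{k+1})$, where $p_{Q+1}=0$, and let $a$ maximize $g$ on $[k]$. Then $a$ has law $p$. By (F3), (F5) and $a\le k\le Q$,
\[
\E g(a)\ge c\,\E\sqrt{\log k}\ge\frac c{\sqrt M}\big(\Ent(p)-\log(1+M)\big)_+ .
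\]
Apply this at the vertices of $\Gamma_{A'}$ in turn. For $p$ use the successive conditional laws of $\bs_{\Gamma_{A'}}$ given $J_{A'}$, and for $g$ the normalized field that the splitting creates at the vertex. This produces a configuration $\bar\omega$ with the same conditional law as $\bs_{\Gamma_{A'}}$. Keeping only its contribution, the factor for $A'$ has mean logarithm at least
\[
\E\log\bar u(\bs_{\Gamma_{A'}})+\frac{c\sqrt\lambda\,b_1}{\sqrt M}\big(\Ent(\bs_{\Gamma_{A'}}|J_{A'})-n\log(1+M)\big).
\]

By (\ref{link}), $\log u(\s_{\Gamma_{A'}})=X_{\cE(A')}+\log\P(\s_{\Gamma_{A'}}|J_{A'})$. Hence (\ref{means}) bounds the first term below by $f|\cE(A')|-\bar Mn$. By Lemma \ref{coarseent} the second term is at least $c'\sqrt\lambda\,b_1\sqrt M\,n$, with $c'=c'(d,m_2)>0$. The gain is of order $\sqrt\lambda$ and the loss is of order $\lambda$, so a small fixed $\lambda$ proves the lemma.
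\end{proof}

\begin{lemma}\label{coarse} {\bf Order at the first level.}
If $m_1\le m_*(d,m_2,K)$, then (\ref{lro}) holds for $j=1$.
\end{lemma}

\begin{proof}
For $A\in\cA$ put $B=\cE(A)\cup\partial A$. Let $\hat v^{\ne}$ be the part of $\hat v(\bs_{\Gamma_{A'}})$ in which $\bar\tau$ differs from $\bs$ at every vertex of $\Gamma_A$. Put $D=3b_2\sqrt{\bar M}$.

By a union bound, typically the second-level energy on $\partial A$ is at most $Dn$ in absolute value for every configuration. Conditioning on $\s'$ in $A'$ then gives
\[
\mu\{\s':\mathcal C_1(A)\}\le e^{2Dn}\frac{\hat v^{\ne}}{\hat v(\bs_{\Gamma_{A'}})}\le e^{3Dn}\frac{\hat v^{\ne}}{v(\s_{\Gamma_{A'}})}.
\]
The following three bounds are also typical:
\[
\log\hat v^{\ne}\le\Psi_A+Mn,\qquad G_{\cE(A)}\le G_B+Mn,\qquad \log v(\s_{\Gamma_{A'}})\ge X_B-Mn .
\]
The first follows from (F6) and (F1), and the second from Lemma \ref{conc}. The third follows from Markov's inequality, since
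\[
\E\frac{e^{X_B}}{v(\s_{\Gamma_{A'}})}=\int|\Sigma|^{-N}\sum_\s\frac{e^{E_B(\s)}}{v(\s_{\Gamma_{A'}})}\,d\gamma=1 .
\]

Now consider $Y(A)=G_B-X_B-\E(G_B-X_B)$, defined for all $A\subset\Lambda$. It vanishes at $\emptyset$ and at $\Lambda$. By Lemma \ref{conc} it satisfies (\ref{incr}) with $\epsilon_i=0$ and $\kappa=Cb=o(M)$. By (\ref{means}), $\E(G_B-X_B)\le f|\cE(A')|$. So Lemma \ref{chain} gives, with probability $1-o(1)$,
\[
G_B-X_B\le f|\cE(A')|+Mn\qquad\text{for all }A\in\cA .
\]

Combine these bounds with Lemma \ref{glue}. The volume terms cancel, and we are left with
\[
\log\mu\{\s':\mathcal C_1(A)\}\le\big(3D+4M+\bar M-c_1b_1\sqrt M\big)n .
\]
Here $D/M$, $\bar M/M$ and $c_1$ do not depend on $m_1$, while $b_1\sqrt M=\sqrt{2/d}\,M/m_1$. This gives (\ref{peierls}) when $m_1$ is small enough.
\end{proof}

\noindent{\bf Proof of THEOREM \ref{main}.}
Part 1 is Lemmas \ref{fine} and \ref{coarse}. For part 2, take any sequence of pairs $(Q,L)$ with $Q\to\infty$ along which the overlap array converges in law. It suffices to identify the limit.

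By (\ref{lro}), $\E R_j(1-R_j)\to0$, so the limiting overlaps take the values $0$ and $1$. Since $1-R_j$ satisfies the triangle inequality, $\{R_j=1\}$ is an equivalence relation on the replicas. The two relations are nested because $R_2\le R_1$. By Lemma \ref{edge}, $\E R_j\to1-m_j$.

Let $\Phi$ be a bounded function of replicas $\s^1,\dots,\s^k$, and write $R_j^{l,l'}=R_j(\s^l,\s^{l'})$. Let $S_j$ be the average over the edges of $J_{j,e}$ evaluated at $\s^1$. Gaussian integration by parts gives
\[
\E[S_j\Phi]=b_j\,\E\Big[\Phi\Big(\sum_{l=1}^kR_j^{1,l}-kR_j^{1,k+1}\Big)\Big],\qquad \E S_j=b_j(1-\E R_j).
\]
By Lemma \ref{conc} the variance of $S_j$ is at most $2/dN$. We obtain the Ghirlanda--Guerra identities in the form
\[
\Big|k\,\E[\Phi R_j^{1,k+1}]-\E\Phi\;\E R_j-\sum_{l=2}^k\E[\Phi R_j^{1,l}]\Big|\le\frac{\sqrt2\,\|\Phi\|_\infty}{b_j\sqrt{dN}}\longrightarrow0 .
\]

In the limit, these identities give the following rule. Conditionally on the two partitions of the first $k$ replicas, replica $k+1$ joins a given class of level $j$ and size $i$ with probability
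\begin{equation}\label{rule}
(i-m_j)/k .
\end{equation}
Because the partitions are nested, this determines the whole conditional law of the new overlaps. By induction it determines the law of the array. Ruelle's cascade satisfies the same identities, with the same means \cite[Chapter 2]{Pa}. The limit is therefore the cascade, which proves (\ref{rpc}).\hfill$\Box$

\section{Examples}

\subsection{A fixed model in three dimensions}

Take $d=3$ and $m_2=1/2$, choose $K$ and $m_1$ as in Theorem \ref{main}, and let $0<\epsilon<1/10$. Fix one sufficiently large $Q$. The following statements then hold for all $L$, and so also in the limit $L\to\infty$. They follow from (\ref{rpc}) and (\ref{rule}). Put $R=(R_1+R_2)/2$.
\begin{enumerate}
\item {\it Three peaks.} The overlap $R$ lies within $\epsilon$ of $0$, $1/2$ and $1$ with probabilities within $\epsilon$ of $m_1$, $m_2-m_1$ and $1-m_2$ respectively.
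\item {\it Ultrametricity.} With probability at least $1-\epsilon$,
\[
R^{1,3}\ge\min(R^{1,2},R^{2,3})-\epsilon .
\]
\item {\it A tree with two levels.} The triple $(R^{1,2},R^{1,3},R^{2,3})$ lies within $\epsilon$ of $(1/2,0,0)$ with probability within $\epsilon$ of $m_1(m_2-m_1)/2$.
\item {\it Lack of self-averaging.} For $j=1,2$, the Gibbs average of $R_j$ has variance over the disorder within $\epsilon$ of $m_j(1-m_j)/3$.
\end{enumerate}

\subsection{Ising spins}

Let $Q=2^p$. Each site then carries $(K+1)p$ Ising spins, of which the first $p$ form the coarse spin. Expanding $J_{j,e}$ in products of Ising spins is, up to normalization, an orthogonal change of variables. The model is therefore a correlated Gaussian random energy model in the sense of \cite{CDGG}, with independent multi-spin couplings of finite range.

Given $\s,q_1,q_2$, the second replica is uniform among the compatible configurations. Hence the usual Ising overlap differs in $L^2$ by $O(p^{-1/2})$ from the average over the sites of $(q_1+Kq_2)/(K+1)$. By Theorem \ref{main} it has three peaks, near $0$, $1/(K+1)$ and $1$, with masses close to $m_1$, $m_2-m_1$ and $1-m_2$, uniformly in the volume.

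\begin{thebibliography}{99}\small
\bibitem{AW} M. Aizenman, J. Wehr, Rounding effects of quenched randomness on first-order phase transitions, Commun. Math. Phys. 130 (1990).
\bibitem{BK} E. Bolthausen, N. Kistler, On a nonhierarchical version of the generalized random energy model, II: Ultrametricity, Stochastic Process. Appl. 119 (2009).
\bibitem{BoK} A. Bovier, I. Kurkova, Derrida's generalised random energy models 1: models with finitely many hierarchies, Ann. Inst. H. Poincar\'e Probab. Statist. 40 (2004).
\bibitem{Ch} S. Chatterjee, Features of a spin glass in the random field Ising model, arXiv:2307.07634.
\bibitem{CHI} H.-B. Chen, F.-H. Ho, V. Issa, Free energy of non-convex vector spin glasses, arXiv:2610.18744.
\bibitem{Sh} F. Chung, R. Graham, P. Frankl, J. Shearer, Some intersection theorems for ordered sets and graphs, J. Combin. Theory A 43 (1986).
\bibitem{CDGG} P. Contucci, M. Degli Esposti, C. Giardin\`a, S. Graffi, Thermodynamical limit for correlated Gaussian random energy models, Commun. Math. Phys. 236 (2003).
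\bibitem{CG} P. Contucci, C. Giardin\`a, The Ghirlanda--Guerra identities, J. Stat. Phys. 126 (2007).
\bibitem{CGGPV} P. Contucci, C. Giardin\`a, C. Giberti, G. Parisi, C. Vernia, Ultrametricity in the Edwards--Anderson model, Phys. Rev. Lett. 99 (2007).
\bibitem{De} B. Derrida, Random-energy model: an exactly solvable model of disordered systems, Phys. Rev. B 24 (1981).
\bibitem{DG} B. Derrida, E. Gardner, Solution of the generalised random energy model, J. Phys. C 19 (1986).
\bibitem{DZ} J. Ding, Z. Zhuang, Long range order for random field Ising and Potts models, Comm. Pure Appl. Math. 77 (2024).
\bibitem{FFS} D. Fisher, J. Fr\"ohlich, T. Spencer, The Ising model in a random magnetic field, J. Stat. Phys. 34 (1984).
\bibitem{FPR} S. Franz, G. Parisi, F. Ricci-Tersenghi, Mosaic length and finite interaction-range effects in a one dimensional random energy model, arXiv:0711.4780.
\bibitem{FT} S. Franz, F. L. Toninelli, Finite-range spin glasses in the Kac limit: free energy and local observables, J. Phys. A 37 (2004).
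\bibitem{GG} S. Ghirlanda, F. Guerra, General properties of overlap probability distributions in disordered spin systems, J. Phys. A 31 (1998).
\bibitem{Ho} F.-H. Ho, Convergence of the free energy of vector spin glasses with non-convex interactions, arXiv:2609.39307.
\bibitem{Ka} J.-P. Kahane, Une in\'egalit\'e du type de Slepian et Gordon sur les processus gaussiens, Israel J. Math. 55 (1986).
\bibitem{Ma} B. Maurey, Some deviation inequalities, Geom. Funct. Anal. 1 (1991).
\bibitem{NS} C. M. Newman, D. L. Stein, Non-mean-field behavior of realistic spin glasses, Phys. Rev. Lett. 76 (1996).
\bibitem{Pa} D. Panchenko, {\it The Sherrington--Kirkpatrick Model}, Springer (2013).
\bibitem{Pei} Y. R. Pei, Towards the spin-glass transition in finite dimensions via blue percolation, arXiv:2609.22301.
\bibitem{Ru} D. Ruelle, A mathematical reformulation of Derrida's REM and GREM, Commun. Math. Phys. 108 (1987).
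\bibitem{Ti} \'A. Tim\'ar, Boundary-connectivity via graph theory, Proc. Amer. Math. Soc. 141 (2013).
\end{thebibliography}

\end{document}
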